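# Exact fractal dimension of depth-first search paths on critical Fortuin–Kasteleyn clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations by Shi, Deng, and Li indicate that randomized depth-first search (DFS) on critical Potts clusters produces paths of dimension $d_{\rm DFS}=1+g/8$, where $g$ is the Coulomb-gas coupling. We prove this law for the critical Fortuin–Kasteleyn (FK) model on the square lattice with $1\le Q<4$. It holds simultaneously for all roots, all paths, and all length scales. The main step shows that the search passes large dual clusters on the left or right according to asymptotically independent fair coins, although its individual decisions are biased. The proof takes as input the convergence of FK loops to the conformal loop ensemble, which is established for $Q=2$ and proved for the whole range in a 2026 preprint.

## I. Introduction

Many fractals in two-dimensional critical systems have exactly known dimensions. For the FK clusters of the $Q$-state Potts model, write
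$$Q=2+2\cos(\pi g/2).$$
The hull and the external perimeter then have dimensions $1+2/g$ and $1+g/8$ [1]. Paths through the interior of a cluster are less well understood. The shortest-path exponent, for instance, has been measured precisely but has no known formula [2].

Shi, Deng, and Li [3] studied the paths produced by DFS with a uniformly random order of neighbors. Their simulations gave $d_{\rm DFS}=1+g/8$, and they proposed a duality with hulls to explain it. They also point to concurrent work by Soares et al. To our knowledge, the law has not been proved for any $Q$.

Several earlier ideas bear on it. On the honeycomb lattice, a self-avoiding walk that avoids dead ends traces a percolation hull [4], and Sheffield's exploration tree is a DFS tree steered by a coloring of faces [5]. Gladkov and Pak found an exact left–right symmetry for a DFS with random handedness [6]. Miller, Sheffield, and Werner showed that coloring the loops of the conformal loop ensemble ${\rm CLE}_{16/g}$ at random produces Schramm–Loewner curves of type ${\rm SLE}_g$, whose dimension is $1+g/8$ [7]. Köhler-Schindler and Lehmkuehler carried this over to randomly colored FK clusters [8].

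DFS on the square lattice is not such a coloring. At a site with three usable exits, each plaquette ahead is passed on one side with probability $2/3$, and the favored side depends on the history. We show that this bias disappears at large scales and that the continuum dimension governs the number of lattice steps. Put
$$D=1+g/8,\qquad \alpha=2-D,$$
and let $\Lambda(x,R)$ be the box of radius $R$ around $x$.

**Theorem 1.** *Fix $1\le Q<4$, so that $8/3\le g<4$, and fix $\varepsilon>0$ and $m\ge1$. For the critical FK model on the $L\times L$ square-lattice torus, the following holds with probability $1-O(L^{-m})$. For every DFS path $\gamma$, from any root, every $x\in\gamma$, and every $1\le R\le\operatorname{diam}\gamma$,*
$$L^{-\varepsilon}R^{D}\le|\gamma\cap\Lambda(x,R)|\le L^{\varepsilon}R^{D}.\tag{1}$$
*In particular, the maximum path length satisfies $\ell_{\max}=L^{D+o(1)}$ in probability, and $\langle\ell_{\max}^m\rangle=L^{mD+o(1)}$.*

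Thus $d_{\rm DFS}$ equals $4/3$ for bond percolation, $11/8$ for $Q=2$, and $17/12$ for $Q=3$. The proof uses the convergence of FK loops to CLE. For $Q=2$ this is due to Kemppainen and Smirnov [9]. For the other values we rely on the preprint [10].

Section II fixes notation and states the results we use. Section III contains the proofs, and Sec. IV discusses their scope.

## II. Model, algorithm, and observables

### A. FK model

A configuration $\omega$ of open edges has weight $Q^{|\omega|/2+\#\text{clusters}}$. We write $\phi$ for the measure on $\mathbb Z^2$ and $A(x;r,R)$ for the square annulus with radii $r<R$. The center is omitted when it is the origin.

A *face* is a dual cluster, that is, a maximal set of plaquettes connected across closed edges. An edge *borders* a face, and a site *touches* it, if an adjacent plaquette belongs to it. Dual clusters *of an annulus* use only connections inside that annulus, and are *inner* if they do not reach its boundary. An *interface* is a piece of an FK loop. It has an open side and a dual side.

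"With high probability" (w.h.p.) means with probability as close to one as desired, at all large scales, once the parameters are suitably chosen. The notation $\delta'\ll\delta$ means that $\delta'$ is chosen small after $\delta$.

### B. DFS process and measured quantities

Give each site an independent uniform ordering of its neighbors. The search moves to the first unvisited neighbor and backtracks when there is none. This is the algorithm of Ref. [3]. Let $\gamma(a,b)$ be the tree path from the root $a$ to $b$. Then $\ell_{\max}$ is the greatest length of such a path when one root is chosen in each cluster.

**Lemma 1.**

*(a) A subpath of $\gamma(a,b)$ is the DFS path between its ends in any subgraph that contains it and avoids the earlier sites of $\gamma(a,b)$.*

*(b) If $\gamma(a,b)$ visits a box, it still does so after edges in the box are opened and orderings there are changed.*

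*(c) Suppose degrees are at most four and $k$ edges are marked. If a marked edge $e$ can be reached from the root by unmarked edges, then $e$ is the first marked edge tried with probability at least $4^{-2k}$.*

*Proof.* At each site, $\gamma(a,b)$ takes the first neighbor from which $b$ can be reached without meeting the path so far. It is therefore the lexicographically first self-avoiding path from $a$ to $b$. Applying this to its initial segments gives (a). A path avoiding the box diverges from $\gamma(a,b)$ outside the box, so it still loses the comparison after the change. This gives (b).

For (c), replace each marked edge by two leaves and delete the root. If one component contains all the leaves, the search enters it before reaching any leaf. Otherwise it enters the desired component first with probability at least $1/4$, and the number of leaves drops. Induction completes the proof. ∎

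### C. Known results

**(K1) Crossings** [11,12]. Rectangles of bounded aspect ratio are crossed with probability bounded away from $0$ and $1$, under any boundary condition. Conditioning outside $A(r/2,2R)$ changes probabilities in $A(r,R)$ by a bounded factor, and likewise for boxes. Events in regions with such buffers are thus independent up to a constant factor per event. The number of edge-disjoint open or dual crossings of an annulus of fixed shape has exponential tails. For $R\ge2r$ and large $k$, the probability of $k$ crossings of $A(r,R)$ is at most $(r/R)^{ck}$.

**(K2) Arms** [12, Sec. 6]. Arms are edge-disjoint open or dual crossings of an annulus. *Five arms* means two dual and three open arms, with an open arm in each sector between the dual ones. *Six arms* means five arms and one more of either type. Their probabilities in $A(r,R)$ are at most $C(r/R)^2$ and $C(r/R)^{2+c}$. Hence, for $\delta\ll\rho$, w.h.p. no point of $\Lambda(n)$ has six arms from distance $\delta n$ to $\rho n$.

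Four alternating arms have probability at least $c(r/R)^{2-c}$ and obey separation and quasi-multiplicativity. By the second-moment method, a square therefore contains, with probability at least $c$, an open edge whose four alternating arms leave through prescribed corridors on its four sides.

**(K3) Scaling limit** [9,10]. The FK loops converge, as curves, to the whole-plane nested ${\rm CLE}_{\kappa'}$ with $\kappa'=16/g\in(4,6]$. On the sphere, given a finite connected family of touching filled loops, the complementary components contain independent CLEs [5,14].

Points visited twice by the loops are double points of ${\rm SLE}_{\kappa'}$-type curves and have dimension at most $3/4$ [13]. By Fubini's theorem and translation invariance, they miss any fixed line. So, for $\delta\ll\rho$, w.h.p. no point of $\partial\Lambda(s)$ has four alternating arms from $\delta s$ to $\rho s$.

**(K4) CLE percolation** [7]. Take a Jordan domain with boundary points $a,b$, and color its outermost CLE loops red or blue by fair coins.

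- Consider the finite chains of touching red loops attached to the left arc, and those of blue loops attached to the right arc. The closures of these two sets lie on opposite sides of a simple curve $\eta$, and both contain it.
- The curve $\eta$ is an ${\rm SLE}_g(\frac{g-6}2;\frac{g-6}2)$.
- Following $\eta$ and revealing each loop it meets is a conformally Markov, target-invariant exploration. The color of each new loop is a fair coin, independent of the past and of the loop's shape.
- Each revealed loop meets $\eta$ in more than one point. No arc of $\eta$ lies in a loop or in the boundary.

Every arc of $\eta$ has Hausdorff dimension $D$ [15]. In the unit disk, the conformal-radius moments of Ref. [16, Sec. 1.2] give, uniformly in $a,b$,
$$P[\operatorname{dist}(0,\eta)\le t]\le C_\varepsilon t^{\alpha-\varepsilon}.\tag{2}$$

We also use two planar facts about a dual cluster $F$ crossing an annulus.

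**(P1)** If an open arm does not touch $F$, the boundary of $F$ supplies two more open arms, one on each side of $F$.

**(P2)** In the absence of six arms, every open arm is joined within the annulus to a site touching $F$. Otherwise $F$ and the two dual clusters bounding the arm's open cluster would be three crossing dual clusters, which give six arms.

Finally, we can *insert* an open path or circuit along a tube of bounded shape. By (K1) and the FKG inequality, the law conditioned on such a path dominates the original law, given the edges outside the tube. So there is a random map that only opens edges in the tube, always creates the path, and sends $\phi$ to a measure at most $C\phi$. We call $C$ the cost. Dual paths are inserted in the same way by closing edges.

## III. Analytical results

### A. Gates and traps

The *gates* of a simple circuit on the dual lattice are the open edges it crosses.

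**Lemma 2.** *For large $k$ and then small $\delta$, w.h.p. $A(s,2s)$ contains a circuit around its center with at most $k$ gates, at mutual distances at least $\delta s$. Moreover, a dual path of diameter at least $s$ passing within $\delta s$ of a gate is connected, within distance $s$, to one of the two arcs at that gate.*

*Proof.* Take $k+2$ nested annuli in $A(s,2s)$, each wider than the last by $s/(4k+4)$ on both sides. W.h.p. the narrowest has at most $k$ edge-disjoint open crossings. This number cannot increase with the width, so it agrees for two consecutive annuli.

Take a minimal cut of the narrower one. By Menger's theorem, its gates lie on distinct edge-disjoint crossings of the wider one. Each gate thus has a long open arm on either side of the circuit.

Choose $1/k\gg\delta_0\gg\dots\gg\delta_k$. If two gates are within $\delta_ks$, some annulus around them with radii $\delta_{i+1}s,\delta_is$ contains no gate. It has two dual and four open arms, which (K2) excludes. Each gate therefore has four alternating arms to distance $\delta_ks/2$. For $\delta\ll\delta_k$, a further dual cluster within $\delta s$ would give six. ∎

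A *trap on $F$* is a circuit with exactly three gates $e_0,e_1,e_2$, connected to one another inside, whose arc between $e_1$ and $e_2$ lies in $F$. We call $e_0$ the entrance, and label the exits so that leaving by $e_1$ keeps $F$ on the left. The *bias* of the trap is
$$\beta=P[e_1\text{ is tried first}]-P[e_2\text{ is tried first}]$$
for a search entering through $e_0$. It depends only on $\omega$ inside the trap. We let $\beta=0$ count as either sign.

Traps of either sign can be built at every scale. In a box of side $u$, place three small squares around a ring. Use (K2) to find in each an edge with tangential dual arms and radial open arms. By insertion, join the dual arms around the ring and the inner open arms at the center. Extend the three outer open arms, and the arc between $e_1$ and $e_2$, to the boundary of the box in disjoint corridors.

This pattern has probability at least $c$. Its open path from $e_1$ to $e_2$ stays at distance $cu$ from $e_0$ and from the outer arm of $e_0$. Take the layout to be mirror symmetric. Reflection preserves $\phi$ and reverses $\beta$, so each sign occurs with probability at least $c/2$.

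We now show that the search has access to such traps. A *corner* in $A=A(r,Kr)$ consists of distinct crossing dual clusters $F,F'$ and a crossing interface $\zeta$. The dual side of $\zeta$ lies in $F'$, and its open side does not touch $F$.

The corner is *served* if, for each sign, $A$ contains a trap on $F$ of that sign and an open path from $\zeta$ to its entrance. This path must keep distance $\delta r$ from $\partial A$, and from every dual cluster outside $F'$ that reaches $\partial A$.

**Lemma 3.** *Given $\varepsilon>0$, there are arbitrarily large $K$, and $\delta>0$, such that for large $r$ an unserved corner exists with probability at most $\varepsilon K^{-2}$.*

*Proof.* The argument is a counting one, in the spirit of Kesten's pattern theorem [17]. Fix a sign. Put $K=16^{J+1}$, $s_j=16^jr$, and $A_j=A(s_j/2,2s_j)$ for $1\le j\le J$. A corner is *served at $j$* if the requirement for this sign holds with $A_j$ in place of $A$.

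By (P1), a corner gives five arms. Three crossing dual clusters have probability $o(K^{-2})$. We may therefore assume that there are exactly two, and hence at most four corners.

Call $j$ *generic* if no point of $\partial\Lambda(s_j)$ has four alternating arms from $\delta_1s_j$ to $s_j/4$, or from $100\delta_2s_j$ to $\delta_1s_j/10$. By (K1) and (K3), we can fix $\delta_2\ll\delta_1\ll1$, independently of $J$, so that half the indices are generic except with probability $O(K^{-3})$.

Suppose a corner is served at no index, and let $j$ be generic. Write $s=s_j$ and $u=\delta_2s$. Some arc of $\partial\Lambda(s)$ runs from $\zeta$ to $F$ in the sector between them. Let $w$ be its first point within $20u$ of $F$, and $w'$ the last earlier point within $20u$ of $\zeta$. By genericity, $F'$ is at distance at least $\delta_1s$ from $w$, and so is $F$ from $w'$.

Make three changes. Apart from the two circuits, all lie within $10u$ of the arc from $w'$ to $w$.

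1. Resample a box on the arc, at distance $50u$ from $w$, so that it contains the pattern above with the chosen sign and with its entrance facing $w'$.
2. Insert a dual circuit in $A(w;30u,40u)$ and a dual path joining it to the dual arm of the pattern. The circuit meets $F$, so the trap is now on $F$.
3. Insert an open circuit in $A(w';30u,40u)$, which meets the original open side of $\zeta$. Join the three open arms of the pattern to it along three separated parallel tubes, with the entrance in the middle.

The box and the open tubes avoid $F$ and $F'$. By genericity, only one dual cluster leads from distance $100u$ to $\delta_1s/10$ around $w$, and only one around $w'$. Hence $F$ changes only in $\Lambda(w,\delta_1s/10)$, while $F'$ and $\zeta$ change only in $\Lambda(w',\delta_1s/10)$. The corner survives, and its status at other indices is unchanged.

The two outer tubes complete an open circuit that shields the middle tube and the entrance from all dual clusters reaching $\partial A_j$. Near $w'$, any such cluster lies in $F'$. For $\delta\ll\delta_2$, the corner is now served at $j$ and at no other index.

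Rounding $w,w'$ to a grid of mesh $u$ leaves boundedly many modifications, each of bounded cost. Let $B$ be the event that some corner is served at no index and half the indices are generic. Then
$$\frac J2\,\phi(B)\le C\sum_j\phi(\text{some corner is served at }j\text{ only})\le 4C\,\phi(\text{five arms})\le C'K^{-2}.$$
The constant $C'$ does not depend on $J$, so a large $J$ proves the lemma. ∎

Call $A=A(r,Kr)$ *regular* if it has the following two properties.

(i) Deleting at most $k$ edges splits its open graph into pieces of diameter less than $\delta r/2$.

(ii) Let $F$ be any union of dual clusters reaching $\partial A$, one of which crosses $A$. Then every open crossing not touching $F$ has a site joined to the entrances of traps on $F$ of both signs. The traps lie in $A$, and the joining open paths keep distance $\delta r$ from $F\cup\partial A$.

**Lemma 4.** *There is $c>0$ such that, for every large $K$, suitable $\delta$ and $k$, and all large $r$, the annulus is regular with probability at least $1-K^{-2-c}$.*

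*Proof.* Exclude six arms in $A'=A(4r,Kr/4)$, using (K2). With $K$ fixed, everything below holds w.h.p. for $1\gg\delta_1\gg\delta_2\gg\delta_3\gg\delta$ and large $k$. We apply Lemmas 2 and 3 around all points of suitable grids, the bound in Lemma 3 paying for the union over grid points. Property (i) follows from Lemma 2.

For (ii), the crossing passes through a gate in $A'$. This gate does not border $F$, so by Lemma 2 it is at distance at least $\delta_1r$ from $F$. By (P2), an open path in $A'$ leads from it to a site touching $F$. Follow that path to its first site $y$ within $\delta_2r$ of $F$.

Take a circuit $\Gamma$ around $y$ from Lemma 2, at scale $\delta_1r/10$. Its gates that do not border $F$ are at distance at least $\delta_2r$ from $F$. Let $e$ be the last gate crossed before $y$, and $H$ the open cluster of $y$ inside $\Gamma$. By (P2), $H$ touches $F$. It does so along its outer boundary, because every component of $F$ reaches $\partial A$.

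Walk from $e$ along this outer boundary until the first site $y'$ touching $F$. The walk follows interfaces, and changes interface only at gates not bordering $F$. Its last interface therefore crosses an annulus around $y'$ with radii $\delta_3r$ and $\delta_2r/4$. The first such crossing forms a corner with $F$. By Lemma 3, it is joined to traps of both signs by paths at distance $\delta r$ from $F$.

It remains to check that the walk, up to the end of that crossing, keeps distance $\delta r$ from $F$. At a closer point, the current interface would extend a distance $\delta_3r/4$ in both directions without its open side touching $F$. If $F$ lies on its open side, its two open arms, its dual side, and (P1) give six arms. If $F$ lies on its dual side, there are three crossing dual clusters. Both cases are excluded by (K2). ∎

### B. Sides of large faces

For a face $F$, consider the first edge of $\gamma(a,b)$ that borders it. Set $Y_F=1$ if $F$ is on the left of that edge and $Y_F=-1$ otherwise. Set $Y_F=0$ if there is no such edge.

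**Theorem 2.** *Fix $\rho,\varepsilon>0$. For large $n$, with $\phi$-probability at least $1-\varepsilon$, the configuration $\omega$ has the following property.*

*Let $\mathcal F$ be a set of faces in $\Lambda(n)$ of diameter at least $\rho n$. Let $G$ be any finite graph that coincides with $\omega$ within distance $\rho n$ of the filled faces, and let $a,b$ be connected sites outside these neighborhoods. Then DFS on $G$ can be coupled with independent fair signs $\chi_F$ so that, with probability at least $1-\varepsilon$,*
$$Y_F\in\{0,\chi_F\}\quad\text{for all }F\in\mathcal F.$$

*Proof.* **The configuration.** W.h.p. the number of faces concerned is at most a constant $N$. For $\rho'\ll\rho$, w.h.p. there are no six arms from $2\rho'n$ to $\rho n/4$.

Put $r_j=(4K)^{j-J}\rho'n$ for $0\le j<J$. Consider the annuli $A(x;r_j,Kr_j)$, with $x$ on a grid of mesh $r_0/2$. By Lemma 4 and (K1), the probability that some $x$ has fewer than $\theta J$ regular annuli is at most
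$$C(\rho')\,(4K)^{2J}\,2^J\,(CK^{-2-c})^{(1-\theta)J}.$$
For small fixed $\theta$ and large fixed $K$, this tends to zero as $J\to\infty$. Fix a configuration with these properties. From now on only the search is random, and we stop it at $b$.

**One face.** Let $M_t$ be the conditional expectation of $Y_F$ given the first $t$ edges tried. This is a martingale bounded by one.

Suppose the search crosses the entrance of a small trap on $F$ before touching $F$. The interior of the trap and the boundary of $F$ are then unvisited, and that boundary joins the two exits on the outside. If it is joined to $b$ through unvisited sites, $\gamma(a,b)$ leaves the trap by the first exit tried, and this determines $Y_F$. Otherwise $Y_F=0$. At the entrance time we therefore have
$$M_t\in\{\beta,0\}.\tag{3}$$

In each regular annulus, consider the open components formed by sites at distance at least $\delta r_j$ from $F$ and from the boundary. Keep those containing entrances of traps on $F$ of both signs. Let $\tau_j$ be the first time that the search, before touching $F$, enters such a component of index $j$. If the search ever touches $F$, property (ii) around the touching point shows that at least $\theta J$ of the $\tau_j$ are finite.

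At time $\tau_j$, the rest of the component is unvisited. Choose a path in it to a trap with $\beta M_{\tau_j}\le0$. Mark the entrance, and mark the edges from (i) that are not on this path. *Trial $j$* lasts until a marked edge is tried, and is a *hit* if that edge is the entrance. By Lemma 1(c), a hit has conditional probability at least $c_0=4^{-2k-2}$.

During trial $j$, the distance to $F$ stays between $\delta r_j/2$ and $4Kr_j$. Hence there is an integer $h$, independent of $J$, such that trials whose indices are congruent modulo $h$ occupy disjoint time intervals. In each congruence class, the squared increments of $M$ over the trials have expected sum at most one.

Fix $\varepsilon'>0$, and call a hit *balanced* if $|M|\le\varepsilon'$ at its end. By Eq. (3) and the choice of sign, every other hit changes $M$ by more than $\varepsilon'$. If $F$ is touched, some class has at least $\theta J/h$ trials. Except with exponentially small probability, that class has at least $c_0\theta J/(2h)$ hits. Markov's inequality gives
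$$P[F\text{ is touched without a balanced hit}]\le he^{-cJ}+\frac{2h^2}{c_0\theta J\varepsilon'^2}.\tag{4}$$

**All faces.** For each face, consider the interval from its first balanced hit until an exit of that trap is tried. These intervals are disjoint for different faces. Otherwise, at the earlier hit, the current path would come within $2\rho'n$ of two large faces without having touched either. The faces give two dual arms, their boundaries give three open arms, and the path gives a sixth arm.

We can thus treat the intervals in chronological order. At the start of each, either $Y_F=0$ is already known, or $Y_F$ is a sign with conditional mean at most $\varepsilon'$ in absolute value. In the latter case, couple it to a fresh fair sign, with error at most $\varepsilon'$. Give fresh signs to all remaining faces. The total error is at most $N\varepsilon'$ plus $N$ times the bound (4). Choose $\varepsilon'$ small and then $J$ large. ∎

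### C. Paths between colored faces

Color the faces red or blue by fair coins. An oriented self-avoiding open path is *$\delta$-admissible* if faces of diameter at least $\delta n$ are red wherever they border it on the left, and blue wherever they border it on the right. Smaller faces are unconstrained.

Rescale by $1/n$, and use a coupling in which the colored loops converge almost surely. Let $F,F'$ be touching filled loops, red and blue respectively, with disjoint interiors. Each component of their complement on the sphere has one red and one blue boundary arc, so (K4) defines a curve in it. Together with $F\cap F'$, these curves form a simple loop $\eta_{F,F'}$.

The next lemma is related to the convergence theorem of Ref. [8], but it allows arbitrary behavior at small faces.

**Lemma 5.** *Almost surely, for each $\varepsilon>0$ there is $\delta>0$ such that the following holds for large $n$. Every $\delta$-admissible path containing an edge between the faces corresponding to $F,F'$ stays within $\varepsilon$ of $\eta_{F,F'}$.*

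*Proof.* Consider $F,F'$ and the filled outermost loops in their complement. Lemma 2, applied on a fine grid, yields a finite connected family of these, including $F,F'$, whose complementary components have diameter less than $\varepsilon/2$. Call these components *cells*. We first enlarge the family until each cell has at most two color changes on its boundary.

Take a cell with at least four. Start the exploration of (K4) between adjacent maximal arcs $I$ (red) and $I'$ (blue), and let $Z$ be the rest of the boundary.

The chance that a revealed loop meets $Z$ before $\eta$ does is positive. It is the same after every stopping time preceding both events, because domains with three marked points are conformally equivalent. By Lévy's zero–one law it equals one. Repeating the argument with the part of $Z$ still exposed shows that infinitely many revealed loops meet $Z$ before $\eta$ does. Their colors are fresh coins, so one of them meets an arc of $Z$ of its own color.

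Say this loop is red, and aim $\eta$ at the far end of $I$. The loop meets $\eta$ at two points and encloses a pocket with it. Red chains from $I$ accumulate on the arc of $\eta$ bounding the pocket. They cannot cross $\eta$, so one of them meets the loop. Thus a finite red chain joins $I$ to another red arc. The blue case is symmetric.

Add this chain to the family. Each resulting cell has fewer color changes than the old one, and only finitely many have four or more. The procedure therefore terminates. There are countably many finite families, so by (K3) the argument applies to all of them simultaneously.

In the final family, call a loop *linked* if a chain of its own color joins it to $F$ or $F'$. Let $S$ be the union of the contact points between linked loops of opposite colors and the closed cells adjacent to them. These contact points lie on $\eta_{F,F'}$ by (K4), so $S$ is within $\varepsilon/2$ of that curve. Each cell in $S$ has one red and one blue arc, so all its bounding loops are linked.

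To leave a neighborhood of $S$, a path must therefore pass between two arcs of the same color that touch in the limit, possibly two arcs of one loop. By Menger's theorem and the absence of six arms, the corresponding lattice arcs are joined near that point by a dual path crossing at most one open edge. This edge has the same color on both sides. If $\delta$ is smaller than every diameter in the family, an admissible path cannot use it. ∎

We need a local version. A crossing of an annulus is *$\delta$-compatible* if no dual cluster of the annulus borders it on both sides, and the color rule holds for inner clusters of diameter at least $\delta n$.

**Lemma 6.** *Take upper limits in the order $n\to\infty$, $\delta\to0$, $M\to\infty$.*

*(a) In an annulus of fixed shape and size $n$, the probability that some compatible crossing meets fewer than $M^{D-\varepsilon}$ grid boxes of size $n/M$ tends to zero.*

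*(b) The probability that $A(n/M,n)$ has a compatible crossing is at most $M^{-\alpha+o(1)}$.*

*Proof.* Insert an open circuit near each boundary of the annulus, leaving margins between the insertion zones and a middle annulus. Give fresh colors to the faces that change. Every face between the circuits lies in an old dual cluster of the annulus, so it borders the crossing on one side only.

A changed face that reaches the middle crosses a margin. If there are at most $k$ such faces, the middle part of a compatible crossing becomes admissible with probability at least $2^{-k}$. By (K1), it suffices to study admissible paths.

For (a), Lemma 2 shows that the path passes between two large faces. By Lemma 5, it then follows an arc, of diameter bounded below, of one of finitely many curves $\eta_{F,F'}$. Every such arc has dimension $D$, and compactness makes the lower bound on box counts uniform over these arcs.

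This argument gives one more fact. Each such arc has a point away from the finitely many loops larger than a given size, again uniformly by compactness. Apply Lemma 2 near that point. For large $K$, w.h.p. every compatible crossing of $A(s,2s)$ then has an edge between two *inner* clusters of diameter at least $s/K$.

For (b), take $A(M^{\varepsilon-1}n,M^{-\varepsilon}n)$ as the middle annulus. By (K1), we can use a fixed $k=k(\varepsilon)$, with error at most $M^{-2}$. There are at least $c\varepsilon\log M$ separated dyadic annuli between radii $M^{-2\varepsilon}n$ and $M^{-\varepsilon}n$. For large $K=K(\varepsilon)$, the preceding fact holds in at least one of them, again with error at most $M^{-2}$.

By Lemma 5, some pair of loops of the stated size in one of these annuli must then have $\eta_{F,F'}$ meeting $\Lambda(2M^{\varepsilon-1})$. The expected number of candidate pairs is $O(\log M)$. Each lies at distance at least $M^{-2\varepsilon}$ from the origin. Given the pair, (K3), the Schwarz lemma, and Eq. (2) bound the probability by $C(M^{3\varepsilon-1})^{\alpha-\varepsilon}$. Since $\varepsilon$ is arbitrary, (b) follows. ∎

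### D. Fractal dimension of DFS paths

A DFS path depends on distant parts of the graph. To obtain local events, we allow arbitrary *completions* of a box. These are finite graphs, with orderings, attached along its boundary.

Suppose a circuit with at most $k$ gates has $a,b$ outside it. By Lemma 1(a), deleting all unused edges outside the circuit leaves $\gamma(a,b)$ unchanged. What remains outside consists of disjoint paths joining gates to one another or to $a,b$. Thus, whatever the completion, the inner part of $\gamma$ comes from DFS on one of at most $C_k$ graphs determined by $\omega$. Theorem 2 applies to each of them.

#### 1. Upper bound

Open all edges of $\Lambda(r)$. Let $U(r,R)$ be the event that, in some completion of $\Lambda(R)$, a DFS path with both ends outside $\Lambda(R)$ visits $\Lambda(r)$. Define $U_1(r,R)$ in the same way, but require the completion to be a subgraph of a larger box with $a,b$ on its boundary. By Lemma 1(b), both events depend only on $A(r,R)$.

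Consider $U_1(n/M,n)$. Except with probability $M^{-2}$, there is a circuit with at most $k(\varepsilon)$ gates in $A(M^{-\varepsilon}n,n)$. The path cuts a box in two, so no dual cluster of the annulus borders it on both sides. Apply Theorem 2 to each of the $C_k$ graphs, with $\chi_F=1$ read as red. The path then contains a compatible crossing of $A(2n/M,M^{-\varepsilon}n/2)$. After adjusting $\varepsilon$, Lemma 6(b) gives, for large $M$ and then large $n$,
$$P[U_1(n/M,n)]\le M^{-\alpha+\varepsilon}.\tag{5}$$

For $U(r,R)$, split the path into its successive passages through $\Lambda(R)$, and put $R'=R(r/R)^\varepsilon$. Except with probability $C(r/R)^2$, at most $k(\varepsilon)$ passages reach $\Lambda(R')$. Divide $A(r,R')$ into $J$ annuli $A(s,Ms)$, separated by buffers of ratio four.

Consider the first passage to reach $\Lambda(s)$. If no earlier passage enters $\Lambda(Ms)$, Lemma 1 shows that $U_1(s,Ms)$ occurs. Otherwise this annulus contains the closest approach of an earlier passage, which can happen for at most $k$ annuli. Equation (5) and (K1) give
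$$P[U(r,R)]\le C(r/R)^2+J^k\,(CM^{-\alpha+\varepsilon})^{J-k}.$$
Taking $M$ large and adjusting $\varepsilon$ again, we obtain for all $1\le r\le R$
$$P[U(r,R)]\le C_\varepsilon(r/R)^{\alpha-\varepsilon}.\tag{6}$$

We finish with the usual moment method [18]. Fix sites $a,b,z_1,\dots,z_m$ of the torus, and set
$$d_i=1+\operatorname{dist}(z_i,\{a,b,z_1,\dots,z_{i-1}\}).$$
Around $z_i$, use the radii up to $d_i/32$, omitting those within a factor $32$ of any $|z_i-z_j|$. This leaves a bounded number of annuli, disjoint and with buffers. If $\gamma(a,b)$ visits every $z_i$, the event $U$ occurs in each annulus. Hence
$$P[z_1,\dots,z_m\in\gamma(a,b)]\le C\prod_i d_i^{-\alpha+\varepsilon/2}.$$
Summing over $z_m,\dots,z_1$ in turn gives
$$\big\langle|\gamma(a,b)\cap\Lambda(x,R)|^m\big\rangle\le CR^{m(D+\varepsilon/2)}.$$
Since $m$ is arbitrary, Markov's inequality and a union bound over $a,b,x,R$ prove the upper bound in Eq. (1).

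#### 2. Lower bound

Fix a small $p>0$ and put $N=\lfloor M^{D-\varepsilon}\rfloor$. We claim that, for large $M$ and all $R\ge R_0(M)$, the following holds with probability at least $1-p$. In every completion of $\Lambda(8R)$, a DFS path with ends outside that visits $\Lambda(R)$ also visits a connected set of $N$ grid boxes of radius $R/M$ meeting $\Lambda(2R)$.

To prove this, take a circuit with at most $k$ gates in $A(4R,8R)$, and divide $A(R,2R)$ into $k+1$ concentric annuli. The path makes at most $k$ passages inside the circuit. So for one of these annuli, the first passage to enter it also crosses it.

This passage is the first that can border the inner clusters of that annulus. It cuts the interior of the circuit in two, so it borders each dual cluster on one side only. By Theorem 2, it contains a compatible crossing. Lemma 6(a) and a union bound over the annuli and the $C_k$ graphs prove the claim.

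Let $R_j=M^jR_0$. Call a box of radius $R_j$ *bad* if some path as in the claim has fewer than $(N/C_0)^j$ sites in the concentric box of radius $3R_j$. Let $p_j$ be the probability of this event, so that $p_0=0$.

Choose the constant $C_0$ so that any $N$ grid boxes include $2N/C_0$ whose sixteenfold enlargements are disjoint. If the claim holds for a bad box, at least half of these selected smaller boxes are bad. There are at most $M^2C^N$ choices of connected set and subset. Thus
$$p_j\le p+M^2C^N(Cp_{j-1})^{N/C_0}.$$
For small $p$ and then large $M$, induction gives $p_j\le2p$ for all $j$. We may also assume $N/C_0\ge M^{D-2\varepsilon}$.

Now let $\gamma,x,R$ be as in Theorem 1. For $R\le CL^\varepsilon$ the bound is trivial after adjusting $\varepsilon$. Otherwise choose $R_j$ comparable to $RL^{-\varepsilon}$.

Within $\Lambda(x,R/2)$, the path has a piece of diameter at least $R/100$ that keeps distance $R/100$ from both its ends. This piece visits a connected set of at least $cL^\varepsilon$ boxes of radius $R_j$. By the same counting, every such set contains at least one box that is not bad, except with probability $CL^2e^{-cL^\varepsilon}$. A union bound over $j$ gives
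$$|\gamma\cap\Lambda(x,R)|\ge c\,(RL^{-\varepsilon})^{D-2\varepsilon}.$$
Adjusting $\varepsilon$ proves the lower bound in Eq. (1).

Finally, by (K1), some cluster has diameter at least $L^{1-\varepsilon}$ with probability tending to one. Its DFS tree contains a path of at least half that diameter, whatever the root. Together with $\ell_{\max}\le L^2$, Eq. (1) gives both statements about $\ell_{\max}$. ∎

## IV. Discussion

We have derived $d_{\rm DFS}=1+g/8$ for uniformly randomized DFS on critical square-lattice FK clusters with $1\le Q<4$. Equation (1) goes beyond the averaged scaling measured in Ref. [3], since it controls every path around each of its sites and at every radius.

The proof also explains the proposed duality $g\leftrightarrow16/g$. Hulls are ${\rm SLE}_{16/g}$-type loops. The search effectively colors the large ones at random and follows the ${\rm SLE}_g$-type interface between the colors. This interface has the same dimension as the external perimeter, although it contains no arc of any hull.

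Our argument needs large faces to touch one another. It therefore does not cover $Q=4$, the tricritical branch, or the full square lattice. Nor does it treat the $O(n)$ realization simulated in Ref. [3], or dimensions above two. On the tricritical branch, the percolation interfaces inside simple CLEs constructed in Ref. [7] also have dimension $1+g/8$. They are natural candidates for the limit of DFS paths there, but that identification remains open.
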